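# On cacti of higher genus and their string operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Families of cacti of genus $g$ act on the homology of the free loop space of a closed oriented manifold. In genus zero this action is the Batalin–Vilkovisky structure of Chas and Sullivan. In positive genus it is known to vanish on all stable classes. We prove that there are non-zero operations in every genus. This holds for all spheres, all compact connected Lie groups, and a class of manifolds which contains the Stiefel manifolds and the full flag manifolds. For Lie groups and odd spheres we give a closed formula for all rational operations in all genera. On an odd sphere the first non-zero operation of genus $g$ lies in degree $2g+1$. If the sphere has dimension at least three, this operation cannot be expressed through operations of lower genus.

## Introduction

Voronov's cacti [V] account for the Batalin–Vilkovisky structure which Chas and Sullivan [CS] found on the homology of the free loop space $LM$ of a closed oriented manifold. Kaufmann [K1] determined their homotopy type by analysing the map which contracts a lobe. He also described them as ribbon graphs of genus zero, and dually as the arc families of [KLP]. Both descriptions make sense in any genus.

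The resulting spaces $\mathcal Cacti_g(n)$ are the spaces of Sullivan chord diagrams with $n$ inputs and one output. Their homology acts on $H_*(LM)$ by work of Cohen–Godin [CG] and Chataur [C]; see [K2] for the Hochschild version. Godin [G] extended the construction to the homology of the moduli spaces of bordered surfaces; see also [Ku].

The question is whether the higher genera contribute anything. Tamanoi showed that in positive genus the operations of degree zero vanish [T1], and that all stable classes act trivially [T2]. Non-zero higher operations are known for *compactified* moduli spaces acting on Hochschild homology [W], and for classifying spaces in place of manifolds [L]. As far as we know, no class of positive genus on the moduli spaces themselves has been shown to act non-trivially for any manifold.

Our main result is that such classes exist in every genus. For every sphere $S^d$ with $d\ge1$ and every $g\geq 1$, some class in
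$$H_{2g+1}(\mathcal Cacti_g(2g+3);\mathbb Z)$$
acts non-trivially on $H_*(LS^d;\mathbb Q)$. More generally, there are non-zero operations in every genus for all compact connected Lie groups of positive dimension (Theorem 4.2.1). The same holds for all simply connected manifolds whose minimal model is pure and satisfies a non-degeneracy condition (Theorem 5.1.2).

For Lie groups and odd spheres we determine the rational operations completely. They are products of determinants of explicit twisted cohomology classes of the mapping class group (Theorem 3.2.2). The genus zero structure for Lie groups was computed by Hepworth [He]. Our formula shows that the degree $2g+1$ is optimal for odd spheres. It also shows that, in the simply connected case, the operad of string operations is not generated in bounded genus (Theorem 4.2.3).

The classes come from moving the inputs around on a fixed surface. They are detected by the top cohomology class of a two-step nilpotent Lie algebra. For spheres this is the Heisenberg algebra, whose cohomology already appears in the calculation of Bödigheimer and Cohen [BC].

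Some of our tools also have precedents. The uniqueness argument for umkehr maps is a version for families of one by Félix and Thomas [FT]. Bundles with fibre $G^k$ over moduli space are used in [CM]. For the circle, our determinant is a relative of Hain's formula for the zero section of the universal Jacobian [Ha].

The paper is organized as follows. Section 1 introduces the cacti of genus $g$ and extends the analysis of the forgetful map to them. Section 2 defines the operations. Section 3 contains the closed formula. Section 4 proves non-triviality for Lie groups and odd spheres, and section 5 treats pure models. The required calculation on configuration spaces is in Appendix A.

Coefficients are rational unless stated otherwise. Throughout, $M$ is a closed connected oriented manifold of dimension $d\ge1$.

## 1 Cacti of higher genus

### 1.1 Arc systems

**1.1.1 Notation.** Let $\Sigma=\Sigma_{g,n}$ be a compact connected oriented surface of genus $g$ with $n\geq1$ input circles and one output circle. All boundary circles are parameterized. The union of the inputs is $S$, the base point of the output is the *root* $*$, and $\Gamma=\Gamma_{g,n}$ is the mapping class group relative to the boundary. Put
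$$k=-\chi(\Sigma)=2g+n-1,\qquad \mathcal H=H^1(\Sigma,S),\qquad \mathcal H^+=H^1(\Sigma,S\cup\{*\}).$$
These groups have ranks $k$ and $k+1$.

In either group let $e_i$ be the coboundary of the characteristic function of the $i$-th input. The quotient by the span of the $e_i$ is the first cohomology $\bar{\mathcal H}$ of the closed surface. The group $\Gamma$ fixes the $e_i$ and acts symplectically on $\bar{\mathcal H}$. It therefore acts trivially on $\det\mathcal H$ and $\det \mathcal H^+$. We fix integral generators of these two lines.

**1.1.2 Definition.** An *arc* is an isotopy class of embedded arcs from an input to the output, with endpoints away from the base points. An *arc system* is a set of arcs which can be realized disjointly. It is *filling* if all complementary regions are discs.

Let $\mathcal A_n$ be the poset of filling systems. A mapping class which preserves such a system preserves the linear order of its arcs along the output, and hence is trivial. So $\Gamma$ acts freely on $\mathcal A_n$, with finitely many orbits. We set
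$$\mathcal Cacti_g(n)=|\mathcal A_n|/\Gamma .$$
This space comes with a map to $B\Gamma$, the moduli space.

**1.1.3 Remark.** This is the usual spine of the space of filling systems with positive weights. The dual of a weighted system is a marked metric ribbon graph in which every edge is traversed once by a lobe and once by the outside circle. For $g=0$ these are the cacti of [K1, Appendices A and B].

**1.1.4 The graphs of an arc system.** For $\sigma\in\mathcal A_n$, let $U=U(\sigma)$ be the set of intervals into which $\sigma$ cuts the inputs, and let $V=V(\sigma)$ be the set of regions. Let $S_\sigma$ and $G_\sigma$ be the graphs with edge set $\sigma$ and vertex sets $U$ and $V$ respectively.

The graph $S_\sigma$ consists of $n$ based circles, and $G_\sigma=S_\sigma\sqcup_UV$ is the cactus. The map $S_\sigma\to G_\sigma$ is a model of $S\to\Sigma$. In particular
$$|U|-|V|=k,\qquad \mathcal H=\mathbb Q^U/\mathbb Q^V,\qquad \mathcal H^+=\mathbb Q^U/\mathbb Q^{V\smallsetminus *},$$
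where $*$ also denotes the region containing the root.

For $\sigma\subset\tau$ the edges in $\tau\smallsetminus\sigma$ form a forest in both $S_\tau$ and $G_\tau$. Collapsing them gives homotopy equivalences $S_\tau\to S_\sigma$ and $G_\tau\to G_\sigma$. It also shows that $V(\sigma)$ is the homotopy pushout of $U(\sigma)\leftarrow U(\tau)\to V(\tau)$.

### 1.2 The forgetful map

The following takes the place of the forgetful quasi-fibration of [K1, section 3.3].

**1.2.1 Proposition.** *Let $g\ge1$, and let $\Pi$ be the kernel of the map $\Gamma_{g,n}\to\Gamma_{g,1}$ which caps all inputs but the first. Then $B\Pi\to B\Gamma_{g,n}$ factors up to homotopy through $\mathcal Cacti_g(n)$.*

*Proof.* It suffices to find a contractible $\Pi$-invariant subposet $\mathcal P_n\subset\mathcal A_n$. Let $\mathcal P_1$ consist of a single filling system. For example, put the input at the centre of the standard $4g$-gon and the output at its vertex, and join the centre to all corners.

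For an arc system $\tau$ on $\Sigma_{g,n+1}$, let $\tau'$ be the set of arcs which do not start at the last input. Let $p(\tau)$ be the image of $\tau'$ in the surface obtained by capping that input. Define $\mathcal P_{n+1}$ to be the poset of systems $\tau$ which meet the last input and satisfy $p(\tau)\in\mathcal P_n$. The regions of $\tau'$ are discs and one annulus. The remaining arcs cut the annulus into discs, so $\tau$ is filling.

We show that $p:\mathcal P_{n+1}\to\mathcal P_n$ is a homotopy equivalence. Deleting arcs retracts $\{\tau: p(\tau)\supset\sigma\}$ onto $p^{-1}(\sigma)$. By Quillen's Theorem A [Q], it is enough to prove that $p^{-1}(\sigma)$ is contractible.

Consider first the poset of possible $\tau'$. Either $\tau'$ maps bijectively to $\sigma$ and the cap lies in a region, or exactly one arc is doubled and the cap lies between its two copies. The isotopy classes of these two kinds correspond to the regions and the arcs of the lift of $\sigma$ to the universal cover of $\Sigma_{g,n}$; compare [KLS] for curves. So this poset is the face poset of the universal cover of $G_\sigma$, which is a tree.

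Now fix $\tau'$, and suppose that its annular region meets the output in $c\geq1$ intervals. The arcs from the last input inside this annulus are indexed by the lifts of these intervals to the universal cover of the annulus, that is, by $\mathbb Z$. A set of them is disjoint exactly when its diameter is at most $c$. The complex of such subsets of $\mathbb Z$ is contractible.

Theorem A, with the same retraction, now applies to $\tau\mapsto\tau'$. Hence $p^{-1}(\sigma)$ is homotopy equivalent to a tree. ∎

## 2 The string operations

### 2.1 Umkehr classes

We use local systems of chain complexes. On a connected space $Y$ these are dg modules over $C_*(\Omega Y)$. For a map $\rho:E\to Y$, let $\mathcal F$ be the local system of chains on its homotopy fibres. Then $H_*(Y;\mathcal F)=H_*(E)$. Morphisms from $\mathcal F$ to a local system $\mathcal L$ are cohomology classes of $E$ with coefficients in $\mathcal L$.

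**2.1.1 Definition.** An *umkehr class* of degree $m$ for $\rho$ is a class $u\in H^m(Y;\mathcal F)$. It defines dual maps
$$u\cap{}:H_*(Y)\to H_{*-m}(E),\qquad \rho_!:H^*(E)\to H^{*+m}(Y).$$

Umkehr classes can be composed, and pulled back along homotopy cartesian squares. The map $\rho_!$ is also defined with coefficients in any local system on $Y$, and it satisfies the projection formula. We need two standard examples; see for instance [CK].

- If $Y$ is a closed oriented manifold, Poincaré duality gives $H^j(Y;\mathcal F)=H_{\dim Y-j}(E)$. For a closed oriented submanifold $E$, the class corresponding to $[E]$ is the one defined by the Pontrjagin–Thom collapse.
- If the homotopy fibres have a top homology group, and this is a trivial local system of lines, the fibrewise fundamental class is an umkehr class. Then $\rho_!$ is integration along the fibre.

### 2.2 The action of cacti

Write $B=\mathcal Cacti_g(n)$. The spaces $M^{V(\sigma)}\subset M^{U(\sigma)}$ and $M^{G_\sigma}\subset M^{S_\sigma}$ are functors of $\sigma$. Taking homotopy colimits over $\mathcal A_n$ and dividing by $\Gamma$ gives maps
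$$E_0\to Y_0\qquad\text{and}\qquad \rho:E\to Y .$$
By 1.1.4 all naturality squares are homotopy cartesian. Hence $E$ is the homotopy pullback of $E_0$ along the restriction map $Y\to Y_0$.

The space of based degree one self-maps of a circle is contractible. So $Y\simeq B\times (LM)^n$, and the outside circle defines a map $\mathrm{out}:E\to LM$.

The normal space of $M^V\subset M^U$ at a constant function is $\mathcal H\otimes TM$. This co-orients $M^V$.

**2.2.1 Proposition.** *There is exactly one umkehr class $u$ of degree $kd$ for $E_0\to Y_0$ which restricts to the class of $M^{V(\sigma)}\subset M^{U(\sigma)}$ for every $\sigma$. Every umkehr class of this degree is a locally constant multiple of $u$.*

*Proof.* The complex $C^*(Y_0;\mathcal F)$ is the homotopy limit of the complexes $C^*(M^U;\mathcal F)$. Their cohomology in degree $j$ is $H_{d|U|-j}(M^V)$. This vanishes for $j<kd$ and is a line for $j=kd$. So $H^{kd}(Y_0;\mathcal F)$ is the ordinary limit of these lines.

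For $\sigma\subset\tau$ the two descriptions of $\mathcal H$ in 1.1.4 agree. This says that $M^{U(\sigma)}$ meets $M^{V(\tau)}$ transversally in $M^{V(\sigma)}$, compatibly with the co-orientations. Hence the preferred generators of the lines correspond to each other. ∎

**2.2.2 Definition.** The *string operation* of $z\in H_i(\mathcal Cacti_g(n))$ is
$$\mu_z:H_*(LM)^{\otimes n}\to H_{*+i-kd}(LM),\qquad \mu_z(v)=\mathrm{out}_*\big(u\cap(z\times v)\big).$$
All the $\mu_z$ are encoded in the dual map
$$\mu^*=\rho_!\,\mathrm{out}^*:H^*(LM)\to H^{*+kd}(B\times (LM)^n).$$

**2.2.3 Remark.** Any Pontrjagin–Thom collapse for the family of diagonals $M^V\subset M^U$ defines a class as in 2.2.1. So the $\mu_z$ are the operations of [V, CG, C]. The constructions of [G, Ku] extend this collapse to ribbon graphs which are not chord diagrams. Thus if $\mu_z\neq0$, the image of $z$ in the homology of moduli space acts non-trivially. No proof below depends on these extensions.

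## 3 The operations of a rational H-space

### 3.1 Bundles of abelian groups

Let $K=K_0\times K_1\times\dots\times K_r$ be a topological abelian group of the following form. The factor $K_0$ is the classifying space of a finite abelian group. For $j\ge1$ the factor $K_j$ is either $S^1$, with $d_j=1$, or $K(\mathbb Q,d_j)$ with $d_j\geq3$ odd. Let $y_j$ generate $H^{d_j}(K_j)$.

Let $L_0,\dots,L_r$ be local systems of lattices on $B$, of ranks $k_j$ and with trivialized determinants. Form the bundle $T\to B$ with fibre $\prod_j L_j\otimes K_j$. For $j\geq1$ it carries a tautological class $\kappa_j\in H^{d_j}(T;L_j\otimes\mathbb Q)$, which vanishes on the zero section. Using the cup product together with the exterior product of coefficients, put
$$\det\kappa_j=\kappa_j^{k_j}/k_j!\in H^{k_jd_j}(T),\qquad D=\sum_{j\geq1}k_jd_j .$$

**3.1.1 Lemma.**

i) *A class in $H^D(T)$ which is annihilated by all $\kappa_j$ is a locally constant multiple of $\prod_j\det\kappa_j$.*

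ii) *The zero section has an umkehr class $u_T$ of degree $D$ which pushes $1$ forward to $\prod_j\det\kappa_j$.*

*Proof.* The products of the $\kappa_j$ split the Leray spectral sequence of $T\to B$. So for every local system $\mathcal L$ of vector spaces on $B$,
$$H^*(T;\mathcal L)=H^*(B;\mathcal L\otimes\Lambda L_1^\vee\otimes\dots\otimes\Lambda L_r^\vee).$$
Multiplication by $\kappa_j$ is induced by the canonical map $\Lambda^iL_j^\vee\to\Lambda^{i+1}L_j^\vee\otimes L_j$. Followed by contraction, this map is multiplication by $\pm(k_j-i)$. So it is rationally split injective for $i<k_j$, which proves i).

A fibre of $T$ has the same rational local systems as a product of odd spheres with the classifying space of a finite group. By Poincaré duality, its cohomology with coefficients in $\mathcal F$ is a line in degree $D$, and this line maps isomorphically to its top rational cohomology. The determinants trivialize the line over $B$, so the Leray spectral sequence gives $u_T$. The push-forward of $1$ is annihilated by the $\kappa_j$ by the projection formula, and i) applies. ∎

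### 3.2 The formula

**3.2.1 Notation.** Call $M$ a *rational H-space of rank $r$* if it is a simple space and $H^*(M)=\Lambda(y_1,\dots,y_r)$ with generators of odd degrees $d_j$. Compact connected Lie groups and odd spheres are examples.

For suitable generators there is a map $f:M\to K$, with $K$ as in 3.1, which matches the classes $y_j$, is an isomorphism on $\pi_1$, and is a rational isomorphism on the higher homotopy groups. We scale the generators so that $\langle y_1\cdots y_r,[M]\rangle=1$.

Write $\mathrm{ev}^*y_j=y_j\times1+a_j\times dt$ on $LM\times S^1$. Comparison with $LK=K\times\Omega K$ shows that the monomials in the $y_j$ and $a_j$ are linearly independent, and that they span the cohomology of each component of $LM$. For $d_j=1$ the class $a_j$ is a winding number. A superscript $(i)$ refers to the $i$-th factor of $(LM)^n$.

On the surface bundle over $Y$, the coboundary of the class $\mathrm{ev}^*y_j$ on the inputs lies in the relative cohomology of degree $d_j+1$. This group is $H^{d_j}(Y;\mathcal H)$, because $H^*(\Sigma,S)$ is concentrated in degree one. We denote the resulting class by $\kappa_j$. By the Künneth formula,
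$$\kappa_j=\sum_i\big(\pm y_j^{(i)}e_i+a_j^{(i)}\varepsilon_i\big).\tag{1}$$
Here $\varepsilon_i\in H^1(B\Gamma;\mathcal H)$ is the coboundary of the class $dt$ on the $i$-th input. The same construction with $\mathcal H^+$, extending classes by zero on the root, defines $\kappa_j^+$.

**3.2.2 Theorem.** *Let $M$ be a rational H-space. For $J\subset\{1,\dots,r\}$ put $y_J=\prod_{j\in J}y_j$. Then for every polynomial $P$ in $a=(a_1,\dots,a_r)$,*
$$\mu^*\big(y_J\,P(a)\big)=\pm P\Big(\sum_i a^{(i)}\Big)\prod_{j\in J}\det\kappa_j^+\prod_{j\notin J}\det\kappa_j .$$

*Proof.* The surface is a fibrewise homology between the inputs and the output. So $\mathrm{out}^*a_j=\rho^*\sum_ia_j^{(i)}$, and by the projection formula we may take $P=1$. Evaluation at the root factors through $E_0$, so we may work with $E_0\to Y_0$.

Let $T\to B$ be the bundle of 3.1 in which all $L_j$ are the integral lattice of $\mathcal H$. Its fibre is $K^U/K^V$. The map $f$ induces $Y_0\to T$, which sends $E_0$ to the zero section and pulls the tautological classes back to the $\kappa_j$. On homotopy fibres it induces $(\Omega f)^k$, a rational homology equivalence. Hence $u_T$ pulls back to an umkehr class for $E_0\to Y_0$.

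Fix $\sigma$, and choose $k$ pairs $(v,v')$ in $U$ which generate the equivalence relation with quotient $V$. On $M^U$ we have
$$\det\kappa_j=\pm\prod_{(v,v')}\big(y_j(v)-y_j(v')\big).$$
The diagonal class of $M$ is $\pm\prod_j(y_j\times1-1\times y_j)$. So $\prod_j\det\kappa_j$ restricts, up to sign, to the Poincaré dual of $M^V$. By 2.2.1 and 3.1.1, the pullback of $u_T$ is $\pm u$.

Let $T^J$ be the bundle in which $\mathcal H$ is replaced by $\mathcal H^+$ for $j\in J$. The preimage of the zero section under $T^J\to T$ is $B\times\prod_{j\in J}K_j$. By 1.1.4 the map $Y_0\to T$ lifts to $T^J$, and on $E_0$ the lift is given by evaluation at the root. Therefore $\mu^*(y_J)$ is, up to sign, the pullback of the push-forward $\zeta\in H^*(T^J)$ of $y_J$.

On $B\times\prod_{j\in J} K_j$, the $j$-th tautological class of $T^J$ vanishes if $j\notin J$ and is a multiple of $y_j$ if $j\in J$. In both cases it annihilates $y_J$, and hence $\zeta$. By 3.1.1 i), the formula holds up to a locally constant factor.

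Finally, on $M^U$ both sides are $\pm y_J(v_0)$ times the dual of $M^V$, where $v_0$ lies over the root. So the factor is a sign, which depends only on $k$, $J$ and the $d_j$. ∎

In particular, $\mu_z$ depends only on the image of $z$ in the homology of moduli space.

**3.2.3 Corollary.** *Let $M$ be a rational H-space of rank $r$ and let $g\geq1$. Then $\mu_z=0$ for all $z\in H_i(\mathcal Cacti_g(n))$ with $i<r(2g+1)$.*

*Proof.* Expand one of the $r$ determinants using (1). The span of the $e_i$ has codimension $2g$, so every non-zero term contains at least $2g$ factors $\varepsilon_i$. A term with exactly $2g$ such factors depends only on their images $\bar\varepsilon_i\in H^1(B\Gamma;\bar{\mathcal H})$. The volume form of $\bar{\mathcal H}$ is a power of the intersection form $\omega$. So such a term is a polynomial of degree $g$ in the classes $\omega(\bar\varepsilon_i,\bar\varepsilon_l)\in H^2(B\Gamma)$.

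These classes vanish. On the closed surface bundle, let $\delta_i$ and $\delta_\infty$ be dual to the sections given by the capped inputs and output. Then $\bar\varepsilon_i$ is the Leray component of $\delta_i-\delta_\infty$, and $\omega(\bar\varepsilon_i,\bar\varepsilon_l)$ is, up to sign, the fibre integral of $(\delta_i-\delta_\infty)(\delta_l-\delta_\infty)$. This product is zero, since the sections are disjoint and have trivial normal bundles.

Thus each determinant has degree at least $2g+1$ along $B$. ∎

## 4 Non-zero operations in every genus

### 4.1 Moving the inputs

From now on $g\geq1$, $n=m+1$, and the inputs are numbered $0,\dots,m$.

Let $W\subset\Sigma_{g,1}$ be the interior of a subsurface of genus $g$ with one boundary component. Let $F$ be the space of ordered configurations $(p_1,\dots,p_m)$ in $W$. Blow up the points to circles, parameterized by means of a trivialization of $TW$. This gives a bundle of surfaces $\Sigma_{g,n}$ over $F$ whose monodromy lies in $\Pi$. By Proposition 1.2.1, it is classified by a map
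$$F\to\mathcal Cacti_g(n).$$

For $Q\subset\{1,\dots,m\}$, let $\mathcal H_Q$ be the quotient of $\mathcal H$ by the $e_i$ with $i\notin Q\cup\{0\}$. It has rank $2g+|Q|$. If we collapse the input $0$ to a point $p_0$, it is the first cohomology of the fixed surface relative to $p_0$ and the points $p_q$, $q\in Q$.

For a set $A\subset\{1,\dots,m\}\smallsetminus Q$ with $|A|=2g+|Q|$, define
$$c(A,Q)=\bigwedge_{i\in A}\varepsilon_i\in H^{|A|}(F;\det\mathcal H_Q)=H^{|A|}(F).$$
Its sign will not matter.

**4.1.1 Proposition.** *Let $r\ge1$, and let*
$$\{1,\dots,m\}=A_1\sqcup\dots\sqcup A_r\sqcup Q,$$
*where $Q$ consists of $N=r(r+1)/2$ elements $q_{jl}$, $1\le j\le l\le r$. Suppose given sets $Q_j$ with $\{q_{jl}:l\ge j\}\subset Q_j\subset Q$ and $|A_j|=2g+|Q_j|$. Then*
$$\prod_{j=1}^r c(A_j,Q_j)\neq0\quad\text{in }H^*(F).$$

The proof is given in Appendix A.

### 4.2 Lie groups and odd spheres

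**4.2.1 Theorem.** *Let $M$ be a rational H-space of rank $r$, for instance a compact connected Lie group or a product of odd spheres. For every $g\ge1$ there is a class*
$$z\in H_i(\mathcal Cacti_g(n);\mathbb Z),\qquad i=2gr+\tfrac12r(r+1),\quad n=2gr+r(r+1)+1,$$
*with $\mu_z\neq0$.*

*Proof.* Take $Q_j=\{q_{jl}:l\ge j\}$. By 3.2.2 we have $\mu^*(1)=\pm\prod_j\det\kappa_j$. Restrict this class to $F\times(LM)^n$. By (1), the coefficient of the monomial
$$\prod_j\Big(\prod_{i\notin Q_j\cup\{0\}}y_j^{(i)}\prod_{i\in A_j}a_j^{(i)}\Big)$$
is $\pm\prod_jc(A_j,Q_j)$. By 4.1.1 it pairs non-trivially with an integral homology class of $F$. Let $z$ be the image of that class. ∎

**4.2.2 Example.** Let $M=S^d$ with $d\geq3$ odd. Let $\theta\in H_0(LM)$ be the class of a point, and let $\eta\in H_{2d-1}(LM)$ be dual to $ya$. The proof gives a rational class $z\in H_{2g+1}(\mathcal Cacti_g(2g+3))$ with
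$$\mu_z(\theta,\theta,\underbrace{\eta,\dots,\eta}_{2g+1})=\theta .$$
By 3.2.3, no class of genus $g$ and smaller degree acts non-trivially, whatever the number of inputs.

**4.2.3 Theorem.** *Let $M$ be a simply connected rational H-space of rank $r$. The operation of Theorem 4.2.1 is not a linear combination of composites of string operations of genus less than $g/\lfloor (r+1)/2\rfloor$. In particular, the operad of string operations on $H_*(LM)$ is not generated in bounded genus. For $r\le2$ it needs a new generator in every genus.*

*Proof.* Grade $H^*(LM)$ by word length in the $y_j$ and $a_j$, and grade homology dually. By 3.2.2, the operation of a class in $H_i(\mathcal Cacti_g(n))$ lowers the length by $rk$ and changes the degree by $i-kd$.

So a composite with $n$ inputs has the same bidegree as our operation only if the genera of its constituents add up to $g$ and their degrees add up to $2gr+r(r+1)/2$. Suppose such a composite is non-zero and has $q$ constituents of positive genus. By 3.2.3 the degrees add up to at least $2gr+qr$. Hence $q\le\lfloor(r+1)/2\rfloor$, and one constituent has genus at least $g/q$. ∎

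## 5 Even spheres and other pure manifolds

### 5.1 The statement

**5.1.1 Definition.** A simply connected $M$ is *non-degenerate pure* if its minimal Sullivan model has the following properties.

- It has finitely many even generators $x_\nu$, possibly none, and odd generators $y_1,\dots,y_r$.
- The differential is given by $dx_\nu=0$ and $dy_j=f_j(x)$.
- Some rational linear combination of the quadratic parts of the $f_j$ is a non-degenerate quadratic form in the $x_\nu$. The combination need not be homogeneous in cohomological degree.

All simply connected spheres are of this kind, and the condition is stable under products. So it holds for simply connected Stiefel manifolds, which are rationally products of spheres. It also holds for the quotient of a simply connected compact Lie group by any torus subgroup. There the $f_j$ are the restrictions of the basic invariant polynomials, and the Killing form provides the required combination.

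**5.1.2 Theorem.** *Let $M$ be non-degenerate pure with $r$ odd generators, and put $N=r(r+1)/2$. For every $g\ge1$ there is a class*
$$z\in H_i(\mathcal Cacti_g(i+N+1);\mathbb Z),\qquad i=r(2g+N),$$
*with $\mu_z\ne0$.*

For the proof, take $Q_j=Q$ for all $j$ in 4.1.1. Put $A=\bigcup A_j$ and $c=\prod_jc(A_j,Q)$, and choose $z\in H_i(F;\mathbb Z)$ with $\langle c,z\rangle\neq0$. We show that $\mu_z\ne0$.

### 5.2 The umkehr map in two stages

Rationalization changes neither the rational homology of our mapping spaces nor the rational local systems on $M^U$. We may therefore replace $M$ by the principal $K$-bundle over $X$ with characteristic classes $f_j$, where
$$X=\prod_\nu K(\mathbb Q,|x_\nu|),\qquad K=\prod_jK(\mathbb Q,|y_j|).$$

Let $Y_0'$ be the homotopy colimit of the homotopy pullbacks $M^U\times_{X^U}X^V$, and let $Y'$ be its pullback to $Y$. A point of $Y'$ consists of a cactus, a map $S\to M$, and an extension of $S\to X$ over $\Sigma$.

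The fibre of $Y_0'\to Y_0$ is $(\Omega X)^k$, which has the homology of a product of odd spheres. Its top homology is trivialized by $\det\mathcal H$, so we can integrate along it. Moreover
$$M^U\times_{X^U}X^V=M^V\times_{K^V}K^U$$
fibres over $K^U/K^V$ with fibre $M^V$. Hence $E_0\to Y_0'$ is pulled back from the zero section of the bundle $T$ with fibre $K^U/K^V$.

Compose these two umkehr classes. Over a fixed $\sigma$, the composite sends $[M^U]$ first to a fundamental class of $M^V\times_{K^V}K^U$, and then to a fundamental class of the fibre $M^V$. By 2.2.1 it is a non-zero multiple of $u$. Thus for $w\in H^*(Y')$ we have, up to a non-zero constant,
$$\rho_!(w|_E)=\int_{Y'/Y}w\prod_j\det\kappa_j .\tag{2}$$
Here $\kappa_j$ is the $j$-th characteristic class of the $K$-bundle on $\Sigma$, relative to the trivialization over $S$ given by the lift to $M$.

### 5.3 The inputs and the output

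The $f_j$ are decomposable, so the $K$-bundle is trivial over the suspension of $\Omega X$. We use the trivialization given by $y_j\mapsto0$ in the model $x_\nu\mapsto\bar x_\nu\,dt$. It determines a splitting $\Omega M\simeq\Omega X\times\Omega K$. Let $a_j$ be the polynomial generators of $H^*(\Omega K)$.

We choose the following inputs.

- At the input $0$, the class $[M]$ of constant loops.
- At each $q\in Q$, the fundamental class of $\Omega X\subset\Omega M$.
- At each $i\in A$, a class $[M]\times v_i$ with $v_i\in H_*(\Omega K)$ arbitrary, mapped to $LM$ by the action of $\Omega K$ on constant loops.

To the output we apply the intersection map $H_*(LM)\to H_{*-d}(\Omega M)$. Over $F$, a path from the input $0$ to the root which avoids $W$ gives a homotopy between the evaluations at its two ends. So applying the intersection map amounts to making the input $0$ and this path constant at the base point. The output is then a based loop.

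Let $Z$ be the pullback of $Y'$ to $F\times(\Omega X)^Q\times(M\times\Omega K)^A$. The loops at the inputs in $A$ project to constant loops in $X$. Therefore
$$Z=\mathcal R\times(\Omega K)^A,\qquad \mathcal R\to\Phi_F\to F,$$
where the two bundles are as follows.

Let $\Sigma'$ be the surface in which the inputs in $A$ are capped, and the input $0$ and the path are collapsed to the root. The fibre $\Phi$ of $\Phi_F\to F$ is the space of maps $\Sigma'\to X$ which send the base points of all boundary circles to the base point. So $\Phi\simeq(\Omega X)^{2g+2N}$. The principal $K^A$-bundle $\mathcal R\to \Phi_F$ consists of the lifts to $M$ of the values at the points $p_i$, $i\in A$.

We first integrate (2) along $K^A$. The map $Z\to T$ is $K^A$-equivariant, and $T/K^A$ is the bundle of 3.1 associated to $\mathcal H_Q$. By 3.1.1 i), integration along $T\to T/K^A$ sends the product of the determinants to the corresponding product for $\mathcal H_Q$, up to sign. A loop in $K$ changes the trivialization over an input, and so changes $\kappa_j$ by a coboundary as in (1). Hence
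$$\int_{K^A}\prod_j\det\kappa_j=\pm\prod_j\det{}_{\mathcal H_Q}\Big(\kappa_j^0+\sum_{i\in A}a_j^{(i)}\varepsilon_i\Big),\tag{3}$$
where $\kappa_j^0$ is a class on $\Phi_F$.

Over $\Phi_F$, the $K$-bundle on $\Sigma'$ is trivialized on the whole boundary, since all boundary loops are based. Let $\Theta_j\in H^{|y_j|-1}(\Phi_F)$ be the integral over $\Sigma'$ of its $j$-th relative characteristic class. Over $E$ the trivialization on the inputs extends over $\Sigma$, so there Stokes' formula gives
$$\pm\Theta_j=\mathrm{out}^*a_j-\sum_{i\in A}a_j^{(i)}.\tag{4}$$

**5.3.1 Lemma.** *Some monomial $w$ in the $\Theta_j$ restricts to a non-zero top-dimensional class of $\Phi$.*

*Proof.* If there are no even generators, take $w=1$. Otherwise choose closed one-forms $\varphi_t$ which represent a basis of the first cohomology of $\Sigma'$ relative to its base points, and which restrict to constant multiples of $dt$ on the boundary circles.

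Then $H^*(\Phi)$ is an exterior algebra on classes $\xi_\nu^t$, and the evaluation map $\Phi\times\Sigma'\to X$ is modelled by $x_\nu\mapsto\sum_t\xi_\nu^t\varphi_t$. On a surface only the quadratic part $\sum f_j^{\nu\nu'}x_\nu x_{\nu'}$ of $f_j$ survives this substitution. So
$$\Theta_j|_\Phi=\pm\sum f_j^{\nu\nu'}\,\xi_\nu^t\,\xi_{\nu'}^{t'}\int_{\Sigma'}\varphi_t\wedge\varphi_{t'} .$$

We may take the basis to consist of three kinds of forms. There are $2g$ forms supported in the interior, on which the pairing is symplectic. For each $q\in Q$ there is a form $d\chi_q$, where $\chi_q$ equals $1$ near the $q$-th input and is supported in a small collar. Finally, for each $q\in Q$ there is a form $\vartheta_q$ with period $\delta_{qq'}$ on the input $q'$.

The form $d\chi_q$ pairs to $\pm1$ with $\vartheta_q$, and to zero with all other basis forms. So the antisymmetric matrix $\int\varphi_t\wedge\varphi_{t'}$ is invertible. By 5.1.1, some linear combination of the $\Theta_j|_\Phi$ is therefore a non-degenerate exterior two-form in the $\xi_\nu^t$. Its top power is non-zero, and hence so is one of the monomials in that power. ∎

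*Proof of Theorem 5.1.2.* Suppose that $\mu_z=0$. Then, for our inputs, $\rho_!$ of every polynomial in the $\mathrm{out}^*a_j$ evaluates to zero. The classes $v_i$ are arbitrary. By the projection formula, the same therefore holds for all polynomials in the $\mathrm{out}^*a_j$ and the $a_j^{(i)}$, $i\in A$. By (4) it holds for the class $w$ of 5.3.1.

By (2) and (3), this says that the class
$$\int_\Phi w\prod_j\det{}_{\mathcal H_Q}\Big(\kappa_j^0+\sum_{i\in A}a_j^{(i)}\varepsilon_i\Big)\in H^*\big(F\times(\Omega K)^A\big)$$
has zero slant product with $z$.

Consider the coefficient of $\prod_j\prod_{i\in A_j}a_j^{(i)}$. Since $|A_j|$ is the rank of $\mathcal H_Q$, no term involving $\kappa_j^0$ contributes to it. The coefficient is therefore $\pm c\cdot\int_\Phi w$, and $\int_\Phi w$ is a non-zero number. This contradicts $\langle c,z\rangle\ne0$. ∎

**5.3.2 Remark.** Theorems 4.2.1 and 5.1.2 together cover all spheres. The argument does not apply to $\mathbb{CP}^n$ for $n\geq2$, where the quadratic parts vanish, and we make no claim about that case.

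## Appendix A: A class on the configuration space of a surface

We prove Proposition 4.1.1.

### A.1 Reduction to the smallest sets $Q_j$

Suppose that $q\in Q_j$ is not one of the $q_{jl}$ with $l\ge j$, and choose $i\in A_j$. Let $F'$ be the configuration space without the point $p_i$. Map $F'\times S^1$ to $F$ by letting $p_i$ circle closely around $p_q$.

With coefficients in $\mathcal H_Q$, the classes $\varepsilon_{i'}$ for $i'\in A_1\cup\dots\cup A_r$, $i'\ne i$, are pulled back from $F'$. The class $\varepsilon_i$ becomes $\pm dt\cdot e_q$ plus a class from $F'$. So integration along $S^1$ sends our product, up to sign, to the same product with $(A_j,Q_j)$ replaced by $(A_j\smallsetminus i,\,Q_j\smallsetminus q)$.

By induction we may assume that $Q_j=\{q_{jl}:l\geq j\}$ for all $j$. Then $m=2gr+2N$.

### A.2 Differential forms

We now use real coefficients. On the fixed surface choose closed one-forms $h^1,\dots,h^{2g}$ which represent a basis of $H^1$. Write $h_i^s$ for the pullback of $h^s$ to $F$ along $p_i$. The $H^1\otimes H^1$ component of the diagonal class is $\sum\omega_{st}h^s\times h^t$, where $(\omega_{st})$ is an invertible antisymmetric matrix. Put
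$$\omega(h_i,h_l)=\sum\omega_{st}h_i^s\wedge h_l^t .$$

The closed forms $\sum_t\omega_{st}h^t$ define sections $\eta_s$ of the flat bundle $\mathcal H_{Q_j}$. Together with the flat sections $e_q$, $q\in Q_j$, they form a frame. Differentiating the integrals along paths from $p_0$ to $p_q$ gives
$$\nabla\eta_s=\sum_{q,t}\omega_{st}h_q^t\,e_q .$$
In particular, the determinant of this frame is flat.

Up to a sign, which we ignore, $\varepsilon_i$ is the Thom class of the section $p_i$. Its image in $H^1(F;\bar{\mathcal H})$ is thus the corresponding component of the diagonal class. So for $i\in A_j$ it has a representative
$$\varepsilon_i=\sum_sh_i^s\,\eta_s+\sum_{q\in Q_j}\gamma_{iq}\,e_q$$
with one-forms $\gamma_{iq}$. The condition that it be closed says that $d\gamma_{iq}=\omega(h_i,h_q)$.

Both the forms and the frame vectors anticommute. So $c(A_j,Q_j)$ is represented, up to a non-zero constant, by
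$$\sum\ \prod_{s=1}^{2g}h^s_{i(s)}\ \prod_{q\in Q_j}\gamma_{i(q),q},\tag{5}$$
where the sum runs, *without signs*, over all bijections $i:\{1,\dots,2g\}\sqcup Q_j\to A_j$.

### A.3 A model

Identify $W$ with $C\smallsetminus\{\infty\}$ for a smooth projective curve $C$ of genus $g$. Then $F$ is the complement in $C^m$ of the divisors $p_i=p_l$ and $p_i=\infty$. We use the Orlik–Solomon model of this arrangement, due to Dupont [D] and based on the work of Morgan [M].

This is a commutative dg algebra model $\mathcal D$ of $F$, compatible with the restriction map from $H^*(C^m)$. It is generated over $H^*(C^m)$ by elements $b_{il}=b_{li}$ of degree one, for $i\neq l$ in $\{1,\dots,m,\infty\}$. The differential $db_{il}$ is the class of the corresponding divisor. The relations are the Arnold relations together with $b_{il}(\alpha_i-\alpha_l)=0$ for $\alpha\in H^{>0}(C)$, where $\alpha_\infty=0$.

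Let $\mathcal D^\circ$ be the quotient by the $b_{i\infty}$ and their differentials. It is generated over $H^*(W^m)$ by the $b_{il}$, with $db_{il}=\omega(h_i,h_l)$. It is a direct sum indexed by the partitions of $\{1,\dots,m\}$. The monomials in the summand of a partition consist of a tree of $b$'s on each block, and at most one class $h^s$ on each block.

The symbols $h_i^s$ and $\gamma_{iq}$, with the differential found in A.2, generate a Sullivan algebra. Its map to the forms on $F$ can therefore be transported to a map to $\mathcal D$ which has the same effect on cohomology. This map sends $h_i^s$ to $h_i^s$.

The coefficient of $b_{il}$ in an element of degree one can be read off from the $H^1\otimes H^1$ components of its differential. So in $\mathcal D^\circ$ we obtain
$$\gamma_{iq}\mapsto b_{iq}+(\text{a linear combination of the }h_l^s).\tag{6}$$
It suffices to show that the image in $\mathcal D^\circ$ of the product of the expressions (5) is not exact.

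### A.4 The nilpotent Lie algebra

Let $\mathcal N$ be the exterior algebra on generators $\alpha_j^s$ and $\beta_{jl}=\beta_{lj}$ of degree one, where $1\le j,l\le r$ and $1\le s\le 2g$. Give it the differential
$$d\alpha_j^s=0,\qquad d\beta_{jl}=\sum\omega_{st}\alpha_j^s\alpha_l^t .$$
This is the cochain complex of a two-step nilpotent Lie algebra. The product of all its generators is not exact, because $d$ lowers the number of $\beta$'s.

Give the elements of $A_j$ the colour $j$, and give $q_{jl}$ the colour $l$. Call a monomial of $\mathcal D^\circ$ *simple* if each block is either a pair carrying no $h$, or a single point carrying one $h$. Define a linear map $\phi:\mathcal D^\circ\to\mathcal N$ as follows. In a simple monomial, replace $h$ by $\alpha$, $b$ by $\beta$, and each lower index by its colour. Send all other monomials to zero.

**A.4.1 Lemma.** *The map $\phi$ is a chain map.*

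*Proof.* On simple monomials this is clear from the two differentials. In general, $d$ annihilates a block which carries an $h$, since products of positive degree classes vanish in $H^*(W)$. It splits any other block into two blocks which both carry an $h$.

The result can be simple only if the block was a pair and all other blocks were already of the permitted kind. So the differential of a non-simple monomial contains no simple monomial. ∎

*Proof of Proposition 4.1.1.* Expand the product of the expressions (5) using (6). A term in which some $b_{iq}$ has been replaced by an $h$ involves fewer than $m=2gr+2N$ indices. It is therefore killed by $\phi$.

Every other term uses each index exactly once, and so is simple. All these terms have the same image under $\phi$, namely
$$\prod_j\Big(\prod_s\alpha_j^s\prod_{l\ge j}\beta_{jl}\Big).$$
Thus $\phi$ sends our cocycle to $\prod_j|A_j|!$ times the product of all generators of $\mathcal N$. By A.4.1, the cocycle is not exact. ∎
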